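\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\spanc}{span}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Degree and jet determination of CR embeddings]
{The growth of the degree and of the jet determination order for
CR embeddings of the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the largest degree of a CR embedding of the unit
sphere in $\C^2$ into the unit sphere in $\C^N$ is $N^{2-o(1)}$.
The exponent in Meylan's degree estimate is therefore optimal. We
also prove that the order of the jets needed to determine such
embeddings at an arbitrary point is $N^{2-o(1)}$, whereas Ebenfelt
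and Lamel showed that order $2(N-1)$ suffices on a dense open set.
Both results come from a representation of $1-c|z_1z_2|^{2d}$, on
the sphere, as a sum of $d^{1/2+o(1)}$ Hermitian squares.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with CR embeddings of the three-sphere into
spheres of high dimension. We find the growth exponent, as the
codimension tends to infinity, of their largest possible degree
(Theorem \ref{T:degree}) and of the number of derivatives needed to
determine them at a point (Theorem \ref{T:jets}). Both results are
derived from a statement about Hermitian sums of squares (Theorem
\ref{T:sos}). Accounts of the two problems can be found in the book
\cite{DA} and in the survey \cite{LM}.

We begin with some notation and the known facts that we shall use.
Let $\B^N$ be the unit ball in $\C^N$, $N\geq2$, and let
$\Sp^{2N-1}$ be its boundary. The {\em degree} of a rational map
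$(P_1,\dots,P_N)/Q$, written in lowest terms, is the largest of the
degrees of $P_1,\dots,P_N,Q$. By Lewy's extension theorem and a
theorem of Forstneri\v c \cite[Theorem 1.4]{Fo}, every nonconstant
germ of a smooth CR map $(\Sp^3,p)\to\Sp^{2N-1}$ is the restriction
of a rational proper map $\B^2\to\B^N$. The denominator of such a map
has no zeros on the closed ball (Cima and Suffridge \cite{CS}). If
$D(N)$ denotes the largest degree of such a map, then
\begin{equation}\label{E:meylan}
D(N)\leq \frac{N(N-1)}{2}
\end{equation}
by a theorem of Meylan \cite[Theorem 1.4]{Me}.

The problem of finding the best degree bound goes back to \cite{Fo}.
D'Angelo conjectured that $D(N)=2N-3$. This is the sharp bound for
monomial maps \cite{DKR}, and it is correct for $N=3$ \cite{Fa} and
$N=4$ \cite{HSY}. Grundmeier \cite{Gr} recently disproved the
conjecture by constructing maps whose degree is of order $N^{3/2}$;
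see also Chen, Gao, Yin, and Yuan \cite{CGYY}. This left the growth
exponent of $D(N)$ between $3/2$ and $2$.

Next, let $J(N)$ be the least integer $k$ such that, for every
$p\in\Sp^3$, two germs of smooth CR maps $(\Sp^3,p)\to\Sp^{2N-1}$ with
the same $k$-jet at $p$ coincide. Ebenfelt and Lamel
\cite[Theorem 2 and Corollary 4]{EL} proved finite jet determination
for constantly degenerate CR embeddings between strictly pseudoconvex
hypersurfaces. In the present situation, they show that jets of order
$2(N-1)$ suffice at the points of a dense open set, which depends on
the two maps. For sphere targets and real-analytic minimal sources,
determination at all points was obtained by Mir and Zaitsev \cite{MZ}.
The number $J(N)$ measures what happens at the points that \cite{EL}
leaves out.

We can now state our results. Logarithms are natural ones.

\begin{thm}\label{T:degree}
For every sufficiently large $N$, there is a polynomial proper
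embedding $\B^2\to\B^N$ of degree at least
$N^2\exp(-(\log N)^{4/5})$. Hence
\[
N^2e^{-(\log N)^{4/5}}\leq D(N)\leq\frac{N(N-1)}2,
\qquad\text{and}\qquad
\lim_{N\to\infty}\frac{\log D(N)}{\log N}=2 .
\]
\end{thm}

\begin{thm}\label{T:jets}
For every sufficiently large $N$,
\[
N^2e^{-(\log N)^{4/5}}\leq J(N)\leq N(N-1).
\]
More precisely, there are polynomial CR embeddings
$F_1,F_2\colon\Sp^3\to\Sp^{2N-1}$ whose jets at $p=(0,1)$ agree for
every order less than $N^2\exp(-(\log N)^{4/5})$, although there is no
automorphism $\varphi$ of $\B^N$ with $F_2=\varphi\circ F_1$ near $p$.
\end{thm}

Both theorems are consequences of the following one.

\begin{thm}\label{T:sos}
There is a constant $C$ with the following property. For every integer
$d\geq16$, there are a number $c>0$ and polynomials
$g_1,\dots,g_n\in\C[z_1,z_2]$ such that
\begin{equation}\label{E:sos}
c^2|z_1z_2|^{2d}+\sum_{i=1}^n|g_i(z)|^2=1,\qquad z\in\Sp^3,
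\end{equation}
and $n\leq\sqrt d\,\exp\big(C(\log d)^{3/4}\log\log d\big)$.
\end{thm}

By \eqref{E:meylan}, any identity \eqref{E:sos} requires
$n+1>2\sqrt d$, so the factor $\sqrt d$ cannot be improved. We deduce
the first two theorems right away.

\begin{proof}[Proof of Theorems \ref{T:degree} and \ref{T:jets}]
Apply Theorem \ref{T:sos} with
$d=\lceil N^2\exp(-(\log N)^{4/5})\rceil$. Since $3/4<4/5$, we have
$n+4\leq N$ for large $N$. Put $h=c(z_1z_2)^d$ and define maps into
$\C^N$ by
\begin{align*}
F_1&=2^{-1/2}(z_1,z_2,h,0,g_1,\dots,g_n,0,\dots,0),\\
F_2&=2^{-1/2}(z_1,z_2,z_1h,z_2h,g_1,\dots,g_n,0,\dots,0).
\end{align*}
These are embeddings which send $\Sp^3$ into $\Sp^{2N-1}$. By the
maximum principle, they map $\B^2$ properly into $\B^N$. Their degrees
are at least $2d$, and with \eqref{E:meylan} this proves Theorem
\ref{T:degree}.

The difference $F_1-F_2$ is divisible by $z_1^d$, so the two maps have
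the same $(d-1)$-jet at $p=(0,1)$. Suppose that $F_2=\varphi\circ F_1$
on $\Sp^3$ near $p$, and hence on $\B^2$, for an automorphism
$\varphi$. By \cite[Theorem 2.2.2]{Ru}, the quotient
\[
\frac{1-\|F_2\|^2}{1-\|F_1\|^2}
=1+\frac{|h|^2(1-\|z\|^2)}{2(1-\|F_1\|^2)}
\]
is then the squared modulus of a holomorphic function without zeros on
$\B^2$. It attains its minimum at the origin and is not constant,
which is impossible. In particular, $J(N)\geq d$.

For the upper bound, let $P/Q$ and $P'/Q'$ represent two germs with
the same $k$-jet at a point of $\Sp^3$, where $k=N(N-1)$. By
\eqref{E:meylan}, the components of $PQ'-P'Q$ have degree at most $k$.
Their restrictions to $\Sp^3$ vanish to order at least $k+1$ at that
point. A nonzero homogeneous holomorphic polynomial cannot vanish on a
real hyperplane, so the components themselves vanish to this order.
Hence they are zero.
\end{proof}

Let us describe the proof of Theorem \ref{T:sos}. We work with
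identities that are Hermitian in auxiliary variables $v_1,\dots,v_a$,
and at the end substitute for these variables recursively. This scheme
is the one used by Grundmeier \cite{Gr}; see also \cite{CGYY}. In
\cite{Gr}, the $a$ variables are multiplied by polynomials of degree
$E$ at the price of about $E+a^2$ squares, and the substitution
produces degree $aE$. The term $a^2$ is responsible for the exponent
$3/2$. Our main point is that it can be replaced by $a^{1+o(1)}$. We
first achieve this for indefinite Hermitian forms with Laurent
polynomial entries, by a recursion for incomplete beta functions. A
second recursion then removes the poles and restores positivity.

We do not know whether $D(N)\geq cN^2$ for some $c>0$. Nor does the
method apply to source balls of dimension three or more, for which we
refer to the bounds in \cite{CGYY}.

The remaining sections are arranged as follows. Section
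\ref{S:admissible} introduces the spaces in which positivity is
recorded. Section \ref{S:cost} sets up a calculus for indefinite
forms, and section \ref{S:beta} carries out the first recursion. The
second recursion is in section \ref{S:monomials}, and Theorem
\ref{T:sos} is proved in section \ref{S:final}.

\section{Admissible spaces}\label{S:admissible}
In this section, we introduce spaces of functions that support a sum
of squares identity on the sphere, and give two ways of enlarging
them.

\subsection{Definition}
Let $\Sigma=\{z\in\Sp^3\colon z_1z_2\neq0\}$. A {\em row} in the
variables $v=(v_1,\dots,v_b)$ is an expression
\[
h(z,v)=\sum_{j=1}^b h_j(z)v_j,\qquad h_j\in\C[z_1^{\pm1},z_2^{\pm1}].
\]
The row is {\em polynomial} if all the $h_j$ are polynomials. All
spaces of rows will be finite-dimensional complex vector spaces. For
such a space $U$, we denote by $H(U)$ the complex span of the products
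$u\overline{u'}$, $u,u'\in U$, regarded as functions on
$\Sigma\times\C^b$.

A space $V$ of polynomial rows is {\em admissible} if it contains
$v_1,\dots,v_b$ and has a basis $h_1,\dots,h_n$ such that
\begin{equation}\label{E:admissible}
\sum_{i=1}^n|h_i(z,v)|^2=\|v\|^2,\qquad (z,v)\in\Sp^3\times\C^b.
\end{equation}
It is enough to have \eqref{E:admissible} for a spanning set. Indeed,
the left hand side is then a positive definite Hermitian form in any
basis of $V$, and this form can be diagonalized. The span of
$v_1,\dots,v_b$ is admissible.

\subsection{Constructions with admissible spaces}
The following perturbation argument is familiar from the construction
of sphere maps with prescribed components (cf.\ \cite{DA}).

\begin{lem}\label{L:enlarge}
Let $V$ be admissible and let $g_1,\dots,g_m$ be polynomial rows with
$\sum|g_j|^2\in H(V)$. Then $V+\spanc\{g_1,\dots,g_m\}$ is admissible.
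\end{lem}

\begin{proof}
Let $h_1,\dots,h_n$ be as in \eqref{E:admissible}. We have
$\sum|g_j|^2=\sum c_{il}h_i\overline{h_l}$ on $\Sigma\times\C^b$, and
by continuity on $\Sp^3\times\C^b$. Taking real parts, we may assume
that $(c_{il})$ is Hermitian. For small $\eps>0$, the matrix
$(\delta_{il}-\eps c_{il})$ is positive definite. Hence there is a
basis $h'_1,\dots,h'_n$ of $V$ with
$\sum|h_i'|^2+\eps\sum|g_j|^2=\|v\|^2$ on $\Sp^3\times\C^b$.
\end{proof}

For a positive integer $a$, put
\[
\cM_a=\{z_1^iz_2^l\colon a\leq i,l\leq3a\}.
\]
Let $\theta(a)$ be the least number with the following property: for
all $\mu_1,\dots,\mu_a\in\cM_a$, there is an admissible space in $a$
variables, of dimension at most $a\,\theta(a)$, which contains
$\mu_1v_1,\dots,\mu_av_a$. By the binomial theorem and Lemma
\ref{L:enlarge}, the span of the rows $v_j$ and $z^\alpha v_j$,
$|\alpha|=\deg\mu_j$, is admissible. Therefore
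\begin{equation}\label{E:thetatrivial}
1\leq\theta(a)\leq6a+2\leq 8a.
\end{equation}
We are going to show that $\theta(a)=a^{o(1)}$ when $a$ runs through
the powers of two.

\begin{lem}\label{L:multiply}
Let $V$ be admissible, in any number of variables. Let
$u_1,\dots,u_l\in V$ and $\mu_1,\dots,\mu_l\in\cM_a$, where $l\leq a$.
Then there is an admissible space $V'\supset V$ which contains
$\mu_1u_1,\dots,\mu_lu_l$ and satisfies
$\dim V'\leq\dim V+a\,\theta(a)$.
\end{lem}

\begin{proof}
Adding zero rows, we may assume that $l=a$. Take the space given by
the definition of $\theta(a)$, with a basis $h_i$ as in
\eqref{E:admissible}, and put
$g_i(z,v)=h_i(z,u_1(z,v),\dots,u_a(z,v))$. The span of the $g_i$
contains every $\mu_ju_j$, and $\sum|g_i|^2=\sum|u_j|^2\in H(V)$. Now
apply Lemma \ref{L:enlarge}.
\end{proof}

\section{The cost of a family of functions}\label{S:cost}
Positivity plays no role in this section and the next. We only count
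the multiplications by monomials that are needed to bring a given
function into a space $H(U)$.

\subsection{Definition}
On $\Sigma$ we put $x=|z_1|^2$, $y=|z_2|^2$, and
\[
\zeta_1=\frac{z_1}{z_2},\quad\zeta_2=\frac1{z_2},\qquad
X=-|\zeta_1|^2=-\frac xy,\quad Y=|\zeta_2|^2=\frac1y .
\]
The equation of the sphere becomes $X+Y=1$. For $i,l\in\mathbb Z$, the
{\em weight} of $\zeta_1^i\zeta_2^l$, and also of $X^iY^l$, is
$|i|+|l|$. An {\em $a$-step} replaces a space of rows $U$ by
\[
U+\spanc\{\nu_1u_1,\dots,\nu_au_a\},
\]
where $u_j\in U$ and the $\nu_j$ are monomials in $\zeta_1,\zeta_2$ of
weight at most $a$. Some or all of the $u_j$ may be zero.

Let $\cF=(\phi_j)$ be a finite family of functions on $\Sigma$, with
repetitions allowed. A {\em sum of type $\cF$ over $U$} is a function
\[
\sum_ju_j\overline{u_j'}\,\phi_j,\qquad u_j,u_j'\in U.
\]
The {\em cost} $c_a(\cF)$ is the least $r$ (possibly infinite) such
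that, for every space of rows $U$, each sum of type $\cF$ over $U$
belongs to $H(U')$ for some $U'$ obtained from $U$ by $r$ successive
$a$-steps.

We write $\cF\sqcup\cG$ for the concatenation of two families. We
write $\cF\prec\cG$ if, for every $U$, each sum of type $\cF$ over $U$
is also a sum of type $\cG$ over $U$. This relation is transitive and
compatible with concatenation. It holds when $\cF$ arises from $\cG$
by deleting members or multiplying them by constants. Moreover,
$(\phi_j+\psi_j)\prec(\phi_j)\sqcup(\psi_j)$.

\begin{lem}\label{L:rules}
The following hold for all positive integers $a$ and $M$.
\begin{enumerate}[(i)]
\item If $\cF\prec\cG$, then $c_a(\cF)\leq c_a(\cG)$.
\item $c_a(\cF\sqcup\cG)\leq c_a(\cF)+c_a(\cG)$.
\item $c_{Ma}(\cF_1\sqcup\dots\sqcup\cF_M)\leq\max_ic_a(\cF_i)$. In
particular, $c_{Ma}(\cF)\leq c_a(\cF)$.
\item $c_a(\cF)\leq M^2c_{Ma}(\cF)$.
\item If $(\phi_j)$ has at most $a$ members and the $m_j$ are
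monomials in $X,Y$ of weight at most $a$, then
$c_a((m_j\phi_j))\leq2+c_a((\phi_j))$.
\item A family of at most $a$ monomials in $X,Y$, of weight at most
$2a$, has $c_a\leq8$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear. For (ii), perform one sequence of steps after the
other. For (iii), perform the $M$ sequences simultaneously.

For (iv), split the $Ma$ products of an $Ma$-step into $M$ groups of
$a$, and write each monomial as a product of $M$ monomials of weight
at most $a$. Then $M^2$ successive $a$-steps yield a space containing
the result of the $Ma$-step.

For (v), write $m_j=\pm|\nu_j|^2$, with $\nu_j$ of the same weight as
$m_j$. Two $a$-steps adjoin the rows $\nu_ju_j$ and $\nu_ju'_j$. Over
the resulting space, $\sum u_j\overline{u'_j}\,m_j\phi_j$ is of type
$(\phi_j)$.

Finally, a family of constants has cost zero. So the family in (vi)
has $c_{2a}\leq2$ by (v), and $c_a\leq8$ by (iv).
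\end{proof}

\subsection{The exchange operation}
The next lemma allows us to replace the values of a rational function
at one set of points by its values at another. Each pole contributes
only one extra member, however many points are exchanged. The
underlying use of the residue theorem is classical. It is the
mechanism behind the duality of Reed--Solomon codes and the low
displacement rank of Cauchy matrices (cf.\ \cite{KKM} for the latter
notion).

\begin{lem}\label{L:exchange}
Let
\[
\Phi(t)=\sum_{i=0}^{e}\psi_it^i+\sum_{i=1}^m\frac{\phi_i}{t-\sigma_i},
\]
where $e,m\geq0$, the $\psi_i$ and $\phi_i$ are functions on $\Sigma$,
and the $\sigma_i$ are distinct real numbers. Let $T$ and $T'$ be
disjoint finite sets of real numbers, containing no $\sigma_i$, with
$|T'|\geq|T|+e$. Then
\[
(\Phi(\tau))_{\tau\in T}\prec
(\Phi(\tau))_{\tau\in T'}\sqcup(\phi_i)_{1\leq i\leq m}.
\]
\end{lem}

\begin{proof}
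Let $u_\tau,u'_\tau\in U$ be given for $\tau\in T$, and put
$W(t)=\prod_{\tau\in T\cup T'}(t-\tau)$. Choose polynomials $P(t)$ and
$Q(t)$ of degree less than $|T|$, with coefficients in $U$, such that
\[
P(\tau)=W'(\tau)u_\tau,\qquad Q(\tau)=u'_\tau,\qquad\tau\in T.
\]
Let $\bar Q$ be obtained from $Q$ by conjugating the coefficients. For
fixed $(z,v)$, the rational function $P(t)\bar Q(t)\Phi(t)/W(t)$ is
$O(t^{-2})$ at infinity, so its residues add up to zero. Its poles are
simple and real, and we obtain
\[
\sum_{\tau\in T}u_\tau\overline{u'_\tau}\,\Phi(\tau)
=-\sum_{\tau\in T'}\frac{P(\tau)}{W'(\tau)}\,\overline{Q(\tau)}\,\Phi(\tau)
-\sum_{i=1}^m\frac{P(\sigma_i)}{W(\sigma_i)}\,\overline{Q(\sigma_i)}\,\phi_i.
\]
The values of $P$ and $Q$ belong to $U$, which proves the lemma.
\end{proof}

\section{Cost estimates for incomplete beta functions}\label{S:beta}
For positive integers $p,q$, we define
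\begin{equation}\label{E:K}
K(p,q)=X^{-p}\sum_{i=0}^{p-1}\binom{p-1}{i}\frac{(-Y)^i}{q+i}.
\end{equation}
A tilde will indicate that $X$ and $Y$ have been interchanged. Put
\begin{gather*}
\kappa(a)=\sup_{q\geq1}\,\max\Big\{c_a\big((K(p,q))_{1\leq p\leq a}\big),\,
c_a\big((\tilde K(p,q))_{1\leq p\leq a}\big)\Big\},\\
G(k)=\max\{1,\kappa(1),\kappa(2),\kappa(4),\dots,\kappa(2^k)\}.
\end{gather*}
Expanding each $K(p,q)$ into its monomials and using Lemma
\ref{L:rules}(ii) and (vi), we see that
\begin{equation}\label{E:kappatrivial}
\kappa(a)\leq8a.
\end{equation}
This section is devoted to the following much better bound.

\begin{thm}\label{T:beta}
For every $k\geq1$, we have $G(k)\leq32\,(100k)^{\sqrt k}$.
\end{thm}

The relation $X+Y=1$, Lemmas \ref{L:rules} and \ref{L:exchange}, and
the definition of $\kappa$ are all symmetric in $X$ and $Y$. Hence
every estimate in this section remains valid, with the same proof,
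when $X$ and $Y$ are interchanged.

\subsection{Some computations}
We need the classical contiguity relations for the incomplete beta
function. For a moment, let $X$ and $Y$ be numbers in $(0,1)$ with
$X+Y=1$. Then
\[
K(p,q)=X^{-p}Y^{-q}\int_0^Ys^{q-1}(1-s)^{p-1}\,ds .
\]
It follows that
\begin{equation}\label{E:complete}
K(p,q)+\tilde K(q,p)=\frac{(p-1)!\,(q-1)!}{(p+q-1)!}\,X^{-p}Y^{-q}.
\end{equation}
Integrating the derivative of $s^q(1-s)^p$ over $[0,Y]$, we find
\[
(p+q)XK(p+1,q)-pK(p,q)=1=qK(p,q)-(p+q)YK(p,q+1).
\]
These are identities between rational functions of $X$, so they also
hold on $\Sigma$. With $(p)_j=p(p+1)\cdots(p+j-1)$, put
\[
\alpha_j(p,q)=\frac{(p+q)_j}{(p)_j}>0,\qquad
S_j(p,q)=\sum_{i=0}^{j-1}\frac{(p+q)_i}{(p)_{i+1}}X^i,\qquad j\geq0,
\]
so that $S_0=0$. By induction on $j$,
\begin{align}
\alpha_j(p,q)X^jK(p+j,q)&=K(p,q)+S_j(p,q),\label{E:shiftp}\\
K(p,q)&=\alpha_j(q,p)Y^jK(p,q+j)+\tilde S_j(q,p).\label{E:shiftq}
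\end{align}
The definition of $S_j$ also gives
\begin{equation}\label{E:cocycle}
S_{j+w}(p,q)=S_j(p,q)+\alpha_j(p,q)X^jS_w(p+j,q).
\end{equation}

The point of the next two lemmas is that the bounds do not depend on
the size of $p$ and $q$.

\begin{lem}\label{L:equal}
For all positive integers $p,q,w$,
\[
c_{4w}\big((S_w(p+j,q))_{0\leq j<w}\big)\leq2\kappa(4w)+2 .
\]
\end{lem}

\begin{proof}
The function $\Phi(t)=(t)_wS_w(t,q)$ is a polynomial in $t$ of degree
less than $w$, and $(t)_w\neq0$ for $t>0$. Let $T=\{p,\dots,p+w-1\}$,
and choose $T'\subset\{1,\dots,3w\}\setminus T$ with $2w$ elements. By
Lemma \ref{L:exchange} and \eqref{E:shiftp},
\[
(S_w(\tau,q))_{\tau\in T}\prec(S_w(\tau,q))_{\tau\in T'}
\prec(X^wK(\tau+w,q))_{\tau\in T'}\sqcup(K(\tau,q))_{\tau\in T'} .
\]
Here $\tau+w\leq4w$. By Lemma \ref{L:rules}(i) and (v), the last two
families have $c_{4w}$ at most $2+\kappa(4w)$ and $\kappa(4w)$,
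respectively.
\end{proof}

\begin{lem}\label{L:triangle}
Let $s=2^l$, $l\geq0$. For all positive integers $p,q$,
\[
c_s\big((S_j(p,q))_{0\leq j<s}\big)\leq18\,l\,G(l+1).
\]
\end{lem}

\begin{proof}
Write $\mathcal S_w=(S_j(p,q))_{0\leq j<w}$. We have
$c_1(\mathcal S_1)=0$. By \eqref{E:cocycle},
\[
\mathcal S_{2w}\prec\mathcal S_w\sqcup\mathcal S_w\sqcup
(X^jS_w(p+j,q))_{0\leq j<w}.
\]
We apply Lemma \ref{L:rules}(iii) to the first two families. To the
third we apply Lemma \ref{L:rules}(v), (iv), and then Lemma
\ref{L:equal}. This gives
\[
c_{2w}(\mathcal S_{2w})\leq c_w(\mathcal S_w)+2+4(2\kappa(4w)+2).
\]
For $w=1,2,4,\dots,s/2$, the increment is at most $18\,G(l+1)$.
\end{proof}

\subsection{The recursion}
We now cut the family $(K(p,q))_{1\leq p\leq a}$ into blocks. In each
block, Lemma \ref{L:triangle} lets us trade the variation of $p$ for a
variation of $q$. Lemma \ref{L:exchange} then moves $q$ to small
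values, where \eqref{E:complete} leads back to the same problem on a
smaller scale.

\begin{lem}\label{L:recursion}
For integers $k>m\geq1$,
\[
\kappa(2^k)\leq20\cdot2^m+40\,k\,G(k-m+1).
\]
\end{lem}

\begin{proof}
Put $l=k-m$, $s=2^l$, $M=2^m$, and $a=Ms$, and note that $2s\leq a$.
Fix $q\geq1$. Write each integer between $1$ and $a$ as $p+j$, where
$0\leq j<s$ and $p$ is one of the $M$ numbers $1,s+1,\dots,a-s+1$. By
\eqref{E:shiftp} and \eqref{E:shiftq},
\begin{multline*}
\alpha_j(p,q)K(p+j,q)=X^{-j}S_j(p,q)+X^{-j}\tilde S_j(q,p)\\
+\alpha_j(q,p)X^{-j}Y^jK(p,q+j).
\end{multline*}
The monomial factors have weight at most $2j<a$. Hence Lemma
\ref{L:rules}(v), Lemma \ref{L:rules}(iii), and Lemma
\ref{L:triangle} give
\begin{equation}\label{E:firsthalf}
c_a\big((K(p+j,q))_{p,j}\big)\leq6+36\,l\,G(l+1)
+c_a\big((K(p,q+j))_{p,j}\big).
\end{equation}

Now fix $p$. By \eqref{E:K}, $K(p,t)$ is a rational function of $t$
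which vanishes at infinity. It has simple poles at $t=-i$,
$0\leq i<p$, whose residues are constant multiples of $X^{-p}Y^i$. We
apply Lemma \ref{L:exchange} with $e=0$, $T=\{q,\dots,q+s-1\}$, and a
set $T'\subset\{1,\dots,2s\}\setminus T$ with $s$ elements. Using
\eqref{E:complete} at the points of $T'$, we obtain
\[
(K(p,q+j))_{0\leq j<s}\prec
(\tilde K(\tau,p))_{1\leq\tau\leq2s}\sqcup
(X^{-p}Y^{-\tau})_{1\leq\tau\leq2s}\sqcup
(X^{-p}Y^i)_{0\leq i<p}.
\]
The first family on the right has $c_s\leq4\kappa(2s)$ by Lemma
\ref{L:rules}(iv). By Lemma \ref{L:rules}(iii), the concatenation of
these families over all $M$ values of $p$ has $c_a\leq4\kappa(2s)$.
Each of the other two families has $c_a\leq8$ by Lemma
\ref{L:rules}(vi). The last term in \eqref{E:firsthalf} is therefore
at most $4\kappa(2s)+16M$.

The same bounds hold with $X$ and $Y$ interchanged. Thus
\[
\kappa(a)\leq6+16M+(36\,l+4)G(l+1)\leq20M+40\,k\,G(l+1).\qedhere
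\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:beta}]
Fix $m\geq2$. We claim that
\begin{equation}\label{E:Gbound}
G(k)\leq2^{m+3}(50k)^{k/(m-1)},\qquad k\geq1 .
\end{equation}
For $k\leq m$, this follows from \eqref{E:kappatrivial}. Let $k>m$.
Since $G$ is nondecreasing, \eqref{E:kappatrivial} and Lemma
\ref{L:recursion} show that $G(k)\leq20\cdot2^m+40kG(k-m+1)$. By
induction on $k$,
\[
G(k)\leq\big(\tfrac52+40k\big)\,2^{m+3}(50k)^{k/(m-1)-1},
\]
which proves \eqref{E:Gbound}. Now take $m=\lceil\sqrt k\rceil+1$.
\end{proof}

\section{Multiplication by monomials of high degree}\label{S:monomials}
We return to admissible spaces and prove the following estimate.

\begin{thm}\label{T:theta}
There is a constant $C_1$ such that
$\theta(2^k)\leq\exp(C_1k^{3/4}\log k)$ for all $k\geq2$.
\end{thm}

The link with section \ref{S:beta} is a sum of $E+1$ squares of degree
$E$. On the sphere, this sum can be reached by a number of $a$-steps
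that does not depend on $E$.

\begin{lem}\label{L:binomial}
Let $a=2^k$ and $E\geq2a$. Let $u(t)$ be a polynomial of degree less
than $a$ with coefficients in a space of rows $U$. Then there is a
space $U'$, obtained from $U$ by $48\,G(k+1)$ successive $a$-steps,
such that
\begin{equation}\label{E:binomial}
\sum_{\beta=0}^E\binom E\beta
\big|z_1^\beta z_2^{E-\beta}u(\beta)\big|^2\in H(U').
\end{equation}
\end{lem}

\begin{proof}
Put $m=2a$ and $q=E-m+1\geq1$. Let $L_0,\dots,L_{m-1}$ be the Lagrange
polynomials for the nodes $0,\dots,m-1$. For real $t$, the expression
$|u(t)|^2$ is a polynomial in $t$ of degree less than $m$. The sum in
\eqref{E:binomial} is therefore equal to
\[
\sum_{\tau=0}^{m-1}|u(\tau)|^2\,b_\tau,\qquad\text{where}\quad
b_\tau=\sum_{\beta=0}^E\binom E\beta x^\beta y^{E-\beta}L_\tau(\beta).
\]
Fix $\tau$ and put $p=m-\tau$, so that $1\leq p\leq m$ and
$p+q-1=E-\tau$. For $0\leq i<q$,
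\[
\binom E{m+i}L_\tau(m+i)=\frac{\lambda}{p+i}\binom{q-1}i,
\qquad\lambda=\frac{(-1)^{p-1}E!}{(q-1)!\,\tau!\,(p-1)!}.
\]
By \eqref{E:K}, the terms of $b_\tau$ with $\beta\geq m$ add up to
$\lambda x^my^{-1}\tilde K(q,p)$. The only other nonzero term is
\[
\binom E\tau x^\tau y^{E-\tau}
=-\lambda x^my^{-1}\,\frac{(p-1)!\,(q-1)!}{(p+q-1)!}\,X^{-p}Y^{-q}.
\]
Hence $b_\tau=-\lambda x^my^{-1}K(p,q)$ by \eqref{E:complete}.

Since $x^my^{-1}=X^mY^{1-m}$, the sum in \eqref{E:binomial} is of type
$(X^mY^{1-m}K(p,q))_{1\leq p\leq2a}$ over $U$. The monomial has weight
less than $4a$. By Lemma \ref{L:rules}(iv), (v), and (iii), this
family has $c_a\leq16(2+\kappa(2a))\leq48\,G(k+1)$.
\end{proof}

\begin{lem}\label{L:scale}
Let $a=2^k$, and let $r$ and $M$ be integers with $r\geq48\,G(k+1)$
and $M\geq2r+3$. Then
\[
\theta(Ma)\leq6(r+1)^2\theta(a)+37M .
\]
\end{lem}

\begin{proof}
Put $A=Ma$, and let $z^{\gamma_1},\dots,z^{\gamma_A}\in\cM_A$ be
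given. We start from the admissible space
$V=\spanc\{v_1,\dots,v_A\}$ and enlarge it repeatedly, keeping the
name $V$, until it contains all the rows $z^{\gamma_j}v_j$.

Sort the indices $j$ according to the integer $i$ for which
\begin{equation}\label{E:strip}
ia\leq|\gamma_j|<(i+1)a .
\end{equation}
Here $2M\leq i\leq6M$. Split each class into groups of at most $a$
indices, using at most $M+(4M+1)\leq6M$ groups altogether. We shall
treat each group while increasing $\dim V$ by at most
$(r+1)^2a\,\theta(a)+6A$. This will give
\[
A\,\theta(A)\leq A+6M\big((r+1)^2a\,\theta(a)+6A\big),
\]
which implies the lemma.

Fix a group $I$, with $i$ as in \eqref{E:strip}, and put
\[
\omega=(z_1z_2)^{2a},\qquad E=(i-3-4r)a .
\]
Since $M\geq2r+3$, we have $3a\leq E<6A$. Write
$\gamma_j=(\gamma_{j1},\gamma_{j2})$. For each $j\in I$, choose an
integer $\eta_j$ with $a\leq\eta_j\leq2a$ in such a way that the
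numbers
\[
\beta_j=\gamma_{j1}-2ar-\eta_j,\qquad j\in I,
\]
are distinct. This is possible because there are $a+1$ choices for
each $j$ and $|I|\leq a$. Put $\eta'_j=|\gamma_j|-(i-3)a-\eta_j$. Then
$a\leq\eta'_j<3a$ by \eqref{E:strip}, and
$E-\beta_j=\gamma_{j2}-2ar-\eta_j'$. As both components of $\gamma_j$
are at least $A\geq(2r+3)a$, we have $0\leq\beta_j\leq E$. Thus
\begin{equation}\label{E:factor}
z^{\gamma_j}=\mu_j\,\omega^rz_1^{\beta_j}z_2^{E-\beta_j},\qquad
\mu_j=z_1^{\eta_j}z_2^{\eta'_j}\in\cM_a .
\end{equation}

Let $U_0=\spanc\{v_j\colon j\in I\}$. Choose a polynomial $u(t)$ of
degree less than $a$, with coefficients in $U_0$, such that
$u(\beta_j)=v_j$ for $j\in I$. Lemma \ref{L:binomial} provides a chain
$U_0\subset U_1\subset\dots\subset U_r$ of $a$-steps such that
\eqref{E:binomial} holds with $U'=U_r$. Note that
$\dim U_l\leq(l+1)a$.

We first enlarge $V$ so that it contains $\omega^lU_l$ for
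$l=0,\dots,r$. This is already true for $l=0$. Suppose that
$\omega^{l-1}U_{l-1}\subset V$. If $\nu=\zeta_1^{e_1}\zeta_2^{e_2}$
has weight at most $a$, then its exponents $e_1$ and $-e_1-e_2$ with
respect to $z_1$ and $z_2$ lie in $[-a,a]$. Hence
$\omega\nu\in\cM_a$, and in particular $\omega\in\cM_a$. It follows
that $\omega^lU_l$ is spanned by at most $(l+1)a$ products of an
element of $\cM_a$ with an element of $\omega^{l-1}U_{l-1}$. These can
be adjoined by $l+1$ applications of Lemma \ref{L:multiply}.

We now have $\omega^rU_r\subset V$. Multiplying \eqref{E:binomial} by
$|\omega|^{2r}$, we get
\[
\sum_{\beta=0}^E\binom E\beta
\big|\omega^rz_1^\beta z_2^{E-\beta}u(\beta)\big|^2\in H(V).
\]
By Lemma \ref{L:enlarge}, we may adjoin the $E+1\leq6A$ polynomial
rows $\omega^rz_1^\beta z_2^{E-\beta}u(\beta)$ to $V$. By
\eqref{E:factor}, one more application of Lemma \ref{L:multiply}
adjoins the rows $z^{\gamma_j}v_j$, $j\in I$. In all, Lemma
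\ref{L:multiply} has been used $1+\sum_{l=1}^r(l+1)\leq(r+1)^2$ times
for this group, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:theta}]
By \eqref{E:thetatrivial}, we may assume that $k$ is large. Put
\[
r=48\,G(k+1),\qquad m=\lceil k^{3/4}\rceil,\qquad M=2^m,\qquad
R=6(r+1)^2 .
\]
Theorem \ref{T:beta} gives $\log R=O(\sqrt k\log k)$, so that
$M\geq2r+3$ for large $k$. Since $G$ is nondecreasing, Lemma
\ref{L:scale} applies with these values of $r$ and $M$ to every power
of two $a\leq2^k$.

Write $k=k_0+lm$ with $0\leq k_0<m$; then $l\leq k^{1/4}$. We have
$\theta(2^{k_0})\leq8M$ by \eqref{E:thetatrivial}. By Lemma
\ref{L:scale} and induction on $j$,
\[
\theta(2^{k_0+jm})\leq8M(R+5)^j,\qquad0\leq j\leq l .
\]
Hence
$\log\theta(2^k)\leq\log(8M)+k^{1/4}\log(R+5)=O(k^{3/4}\log k)$.
\end{proof}

\section{Constructing the sum of squares; proof of Theorem
\ref{T:sos}}\label{S:final}
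Let $d\geq16$, and let $a=2^k$ be the least power of two with
$a^2\geq d$. Then $k\geq2$ and $a<2\sqrt d\leq d$. With
$l=\lfloor d/a\rfloor\leq a$, we can write
\[
d=d_1+\dots+d_l,\qquad a\leq d_j<2a .
\]
The monomials $\mu_j=(z_1z_2)^{d_j}$ belong to $\cM_a$. Applying Lemma
\ref{L:multiply} to $\spanc\{v_1,\dots,v_l\}$, we obtain an admissible
space $V$ in $l$ variables which contains $\mu_1v_1,\dots,\mu_lv_l$
and has dimension
\[
n\leq l+a\,\theta(a)\leq4\sqrt d\;\theta(a).
\]
Since $k=O(\log d)$, Theorem \ref{T:theta} shows that $n$ satisfies
the bound in Theorem \ref{T:sos}.

The left hand side of \eqref{E:admissible} is a positive definite
Hermitian form in a basis of $V$. It remains positive definite when we
subtract $\eps^2\sum|\mu_jv_j|^2$ for a small $\eps>0$. Hence there
are $h_1,\dots,h_n\in V$ such that
\begin{equation}\label{E:last}
\sum_{j=1}^l|v_j|^2-\sum_{j=1}^l|\eps\mu_j(z)v_j|^2
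=\sum_{i=1}^n|h_i(z,v)|^2,\qquad(z,v)\in\Sp^3\times\C^l .
\end{equation}
As in \cite{Gr}, we now substitute recursively: let $v_1(z)=1$ and
$v_{j+1}(z)=\eps\mu_j(z)v_j(z)$. The left hand side of \eqref{E:last}
telescopes to $1-\eps^{2l}|z_1z_2|^{2d}$. Thus \eqref{E:sos} holds
with $c=\eps^l$ and $g_i(z)=h_i(z,v_1(z),\dots,v_l(z))$. Theorem
\ref{T:sos} is proved, and with it Theorems \ref{T:degree} and
\ref{T:jets}. \qed

\begin{thebibliography}{99}

\bibitem{CGYY}
J.~Chen, Y.~Gao, W.~Yin, and P.~Yuan.
Degree estimates for rational proper maps between balls.
Preprint, arXiv:2612.43394.

\bibitem{CS}
J.~A. Cima and T.~J. Suffridge.
Boundary behavior of rational proper maps.
{\em Duke Math. J.} 60 (1990), 135--138.

\bibitem{DA}
J.~P. D'Angelo.
{\em Rational Sphere Maps}.
Progress in Mathematics 341, Birkh\"auser, Cham, 2021.

\bibitem{DKR}
J.~P. D'Angelo, \v S.~Kos, and E.~Riehl.
A sharp bound for the degree of proper monomial mappings between balls.
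{\em J. Geom. Anal.} 13 (2003), 581--593.

\bibitem{EL}
P.~Ebenfelt and B.~Lamel.
Finite jet determination of constantly degenerate CR embeddings.
arXiv:math/0206287 (2002); the numbering refers to this version.
Published as: Finite jet determination of CR embeddings.
{\em J. Geom. Anal.} 14 (2004), 241--265.

\bibitem{Fa}
J.~J. Faran.
Maps from the two-ball to the three-ball.
{\em Invent. Math.} 68 (1982), 441--475.

\bibitem{Fo}
F.~Forstneri\v c.
Extending proper holomorphic mappings of positive codimension.
{\em Invent. Math.} 95 (1989), 31--61.

\bibitem{Gr}
D.~Grundmeier.
A note on degree estimates for proper holomorphic maps between balls.
Preprint, arXiv:2612.27049.

\bibitem{HSY}
T.~Hu, M.~Shi, and P.~Yuan.
Sharp degree bound for rational proper maps from $\B^2$ to $\B^4$.
Preprint, arXiv:2609.15698.

\bibitem{KKM}
T.~Kailath, S.-Y. Kung, and M.~Morf.
Displacement ranks of matrices and linear equations.
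{\em J. Math. Anal. Appl.} 68 (1979), 395--407.

\bibitem{LM}
B.~Lamel and N.~Mir.
Two decades of finite jet determination of CR mappings.
{\em Complex Anal. Synerg.} 8 (2022).

\bibitem{Me}
F.~Meylan.
Degree of a holomorphic map between unit balls from $\C^2$ to $\C^n$.
{\em Proc. Amer. Math. Soc.} 134 (2006), 1023--1030.

\bibitem{MZ}
N.~Mir and D.~Zaitsev.
Unique jet determination and extension of germs of CR maps into spheres.
{\em Trans. Amer. Math. Soc.} 374 (2021), 2149--2166.

\bibitem{Ru}
W.~Rudin.
{\em Function Theory in the Unit Ball of $\C^n$}.
Springer-Verlag, New York, 1980.

\end{thebibliography}
\end{document}
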